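# The third term in Widom's formula: Fisher–Hartwig asymptotics in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Widom–Sobolev formula describes traces of functions of truncated Wiener–Hopf operators with discontinuous symbols up to an error $o(L^{d-1}\log L)$. We prove that there is a third term, of order $L^{d-1}$. For a class of test functions containing all Rényi entropies, the remainder is $O(L^{d-1-\kappa})$. This holds in every dimension, for piecewise $C^2$ or convex domains, and for matrix-valued symbols. For the free Fermi gas we compute the new term in closed form. We obtain a multidimensional Fisher–Hartwig formula, the area term of the entanglement entropy, the asymptotics of the mutual information of separated regions, and the Landau–Widom eigenvalue law with remainder $O(L^{d-1})$.

## 1. Introduction

### 1.1. Previous results

Let $D=-i\nabla$ and let $P_\Omega$ be multiplication by $1_\Omega$. For a bounded $N\times N$ matrix symbol $a$ on $\mathbb R^d$, let $W_\Omega(a)=P_\Omega a(D)P_\Omega$, acting on $L^2(\Omega;\mathbb C^N)$. For bounded domains $\Lambda,\Gamma$ with outer normals $n=n(x)$ and $m=m(\xi)$, put
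$$T_L=W_{L\Lambda}(1_\Gamma),\qquad \mathsf A=\int_{\partial\Lambda}\int_{\partial\Gamma}|n\cdot m|\,d\sigma\,d\sigma .$$
Here $\sigma$ is surface measure (counting measure if $d=1$). Widom [W] conjectured that, for $f(0)=0$,
$$\operatorname{tr}f(T_L)=f(1)\frac{|\Lambda||\Gamma|}{(2\pi)^d}L^d+\frac{\mathsf A\,L^{d-1}\log L}{(2\pi)^{d+1}}\int_0^1\frac{f(t)-tf(1)}{t(1-t)}dt+o(L^{d-1}\log L).\tag{1.1}$$

The case $d=1$ is due to Landau and Widom [LW]. Sobolev proved the conjecture [S1] and extended it to piecewise smooth domains and nonsmooth $f$ [S2–S4]. Gioev and Klich [GK] connected it with entanglement entropy, and Leschke, Sobolev and Spitzer [LSS] proved the resulting enhanced area law. Bollmann and Müller [BM] treated matrix-valued symbols.

In 2026, Fournais, Larsen, Seiringer and Solovej reached sets of finite perimeter (see the account in [KL]). Kulikov and Larsen [KL] and Azimifard [A] obtained uniform eigenvalue bounds, which [KL] applies to very rough $f$. Ma and Zheng [MZ] proved the analogue of (1.1) for Schrödinger operators.

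These general asymptotic formulas stop at $o(L^{d-1}\log L)$. Further terms are raised as a problem in [KL], and [MZ] lists remainders of surface order as a further question. The missing term is only a logarithm smaller than the entropy itself. In the mutual information of two separated regions, the terms in (1.1) cancel completely.

For $d=1$ the next term is the classical Fisher–Hartwig constant [BW, JK]. For $d\ge2$ I know of it only in special cases. The trace of $T_L^2$ is computed for unions of boxes in [KL]. For two balls, Smith, Le Doussal, Majumdar and Schehr [SLMS] derived the term in the physics literature by separating variables. Swingle [Sw] gave a physical derivation of the mutual information.

### 1.2. Setting

**Domains.** Let $\Omega$ be a bounded open set with Lipschitz boundary, not necessarily connected. Let $\partial_r\Omega$ be the set of $x\in\partial\Omega$ for which some unit vector $n$ satisfies $B(x-rn,r)\subset\Omega$ and $B(x+rn,r)\cap\Omega=\emptyset$. Call $\Omega$ *regular* if, for some $\beta\in(0,1]$ and all $0<r\le1$,
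$$\sigma(\partial\Omega\setminus\partial_r\Omega)\le Cr^\beta,\qquad |\{\operatorname{dist}(\cdot,\partial\Omega)<r\}|\le 2r\sigma(\partial\Omega)+Cr^{1+\beta}.\tag{1.2}$$
Lipschitz domains bounded by finitely many $C^2$ faces with Lipschitz edges are regular, because the ball condition fails only within $O(r)$ of the edges. All convex bodies are regular, by the rolling-ball lemma of [SW] and Steiner's formula.

For a unit vector $e$, put $V_\Omega(e)=\int_{\partial\Omega}|n\cdot e|\,d\sigma$ and
$$\mathcal E_\Omega(e)=\lim_{r\downarrow0}\left[\int_r^\infty\frac{|\Omega\triangle(\Omega+te)|}{t^2}dt-V_\Omega(e)\Big(1+\log\frac1r\Big)\right].$$
The limit exists by (2.2) below. The new geometric coefficient is
$$\mathsf B=\int_{\partial\Lambda}\!\int_{\partial\Gamma}|n\cdot m|\log|n\cdot m|\,d\sigma\, d\sigma+\int_{\partial\Gamma}\mathcal E_\Lambda(m)\,d\sigma+\int_{\partial\Lambda}\mathcal E_\Gamma(n)\,d\sigma .$$
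For convex bodies, Fubini's theorem turns this into
$$\mathsf B=\iint|n\cdot m|\,\log\big(|n\cdot m|\,\ell_\Lambda(x,m)\,\ell_\Gamma(\xi,n)\big)\,d\sigma\, d\sigma,$$
where $\ell_\Omega(x,e)$ is the length of the chord through $x$ parallel to $e$.

**Test functions.** Let $\mathsf t(z)=1/(1+e^z)$. For $f\in C[0,1]$ put
$$F_f=f\circ\mathsf t-f(1)\,\mathsf t-f(0)(1-\mathsf t).$$
Let $0<\vartheta\le\pi/2$ and $0<\gamma\le1$. We write $f\in\mathcal A_{\vartheta,\gamma}$ if $F_f$ is holomorphic near the strip $|\operatorname{Im}z|\le\vartheta$ and
$$\|f\|_{\vartheta,\gamma}:=\sup_{|\operatorname{Im}z|\le\vartheta}|F_f(z)|e^{\gamma|\operatorname{Re}z|}<\infty .$$
The union $\mathcal A$ of these classes contains every function holomorphic near $[0,1]$. It also contains every Rényi function $h_\alpha(t)=\frac{1}{1-\alpha}\log(t^\alpha+(1-t)^\alpha)$, $\alpha>0$, including $h_1(t)=-t\log t-(1-t)\log(1-t)$.

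Below, $\psi$ is the digamma function, $\gamma_E$ is Euler's constant, and $G$ is the Barnes function.

### 1.3. New results

Throughout, $d\ge1$ and $\Lambda,\Gamma\subset\mathbb R^d$ are regular.

**Theorem 1 (the third term).** *Let $f$ be absolutely continuous on $[0,1]$, with $f(0)=0$ and $\int_0^1|f'(t)|(t(1-t))^{-\gamma}dt<\infty$ for some $\gamma>0$. Then*
$$\begin{aligned}\operatorname{tr}f(T_L)={}&f(1)\frac{|\Lambda||\Gamma|}{(2\pi)^d}L^d\\&+\frac{L^{d-1}}{(2\pi)^{d+1}}\int_0^1\frac{f(t)-tf(1)}{t(1-t)}\left[\mathsf A\log L+\mathsf B-\mathsf A\operatorname{Re}\psi\Big(\frac12+\frac{i}{2\pi}\log\frac{1-t}{t}\Big)\right]dt+o(L^{d-1}).\end{aligned}$$
*If $f\in\mathcal A$, the remainder is $O(L^{d-1-\kappa})$ for some $\kappa>0$.*

**Theorem 2 (eigenvalue counting).** *Let $N_L(\lambda)$ be the number of eigenvalues of $T_L$ greater than $\lambda$. For every $\gamma>0$, all $0<\lambda<1$ and all $L\ge2$,*
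$$\left|N_L(\lambda)-\frac{|\Lambda||\Gamma|}{(2\pi)^d}L^d-\frac{\mathsf A\,L^{d-1}\log L}{(2\pi)^{d+1}}\log\frac{1-\lambda}{\lambda}\right|\le\frac{C_\gamma\, L^{d-1}}{(\lambda(1-\lambda))^\gamma}.$$

Now let $a=a_11_\Gamma+a_21_{\Gamma^c}$, where $a_1,a_2$ are smooth Hermitian matrix symbols, constant outside a compact set, with $0\le a_j\le1$. They need not commute. Put
$$\Delta_L(f)=\operatorname{tr}\big[f(W_{L\Lambda}(a))-W_{L\Lambda}(f(a))\big].$$
The logarithmic coefficient of [BM] is
$$\mathfrak W_1(f)=\frac1{(2\pi)^{d+1}}\int_{\partial\Gamma}V_\Lambda(m)\int_0^1\frac{\operatorname{tr}[f(ta_1+(1-t)a_2)-tf(a_1)-(1-t)f(a_2)]}{t(1-t)}\,dt\,d\sigma .$$

**Theorem 3 (matrix-valued symbols).** *There is a linear functional $\mathfrak W_2$ on $\mathcal A$ such that, for $f\in\mathcal A_{\vartheta,\gamma}$ and $L\ge2$,*
$$\big|\Delta_L(f)-\mathfrak W_1(f)L^{d-1}\log L-\mathfrak W_2(f)L^{d-1}\big|\le C\|f\|_{\vartheta,\gamma}L^{d-1-\kappa}.$$
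*The constants $C,\kappa>0$ depend only on $\Lambda,\Gamma,a_1,a_2,\vartheta,\gamma$.*

Formulas (6.2), (7.3) and (7.4) express $\mathfrak W_2$ as an explicit term plus a half-space term. We do not evaluate the half-space term for noncommuting symbols. No closed form for it is known even for smooth symbols [BM].

**Corollary 4.** *The following hold with remainder $O(L^{d-1-\kappa})$, where $\kappa>0$ may depend on $u$ or $\alpha$.*

*(a) Fisher–Hartwig formula. For $|\operatorname{Im}u|<\pi$,*
$$\begin{aligned}\log\det\big(1+(e^u-1)T_L\big)={}&u\frac{|\Lambda||\Gamma|}{(2\pi)^d}L^d\\&+\Big(\frac L{2\pi}\Big)^{d-1}\left[\frac{u^2}{8\pi^2}(\mathsf A\log L+\mathsf B)+\frac{\mathsf A}2\log\Big(G\big(1+\tfrac{iu}{2\pi}\big)G\big(1-\tfrac{iu}{2\pi}\big)\Big)\right].\end{aligned}$$

*(b) Entanglement entropy. For $\alpha>0$,*
$$S_\alpha(L\Lambda):=\operatorname{tr}h_\alpha(T_L)=\Big(\frac L{2\pi}\Big)^{d-1}\left[\frac{1+\alpha}{24\alpha}(\mathsf A\log L+\mathsf B)+\frac{\mathsf A}4\Upsilon_\alpha\right],$$
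*where $\Upsilon_\alpha=-\pi^{-2}\int_{\mathbb R}h_\alpha(\mathsf t(z))\operatorname{Re}\psi(\frac12+\frac{iz}{2\pi})\,dz$.*

*(c) Mutual information. If $\Lambda_1,\Lambda_2$ are regular and have disjoint closures, then*
$$S_\alpha(L\Lambda_1)+S_\alpha(L\Lambda_2)-S_\alpha(L(\Lambda_1\cup\Lambda_2))=\frac{1+\alpha}{12\alpha}\Big(\frac L{2\pi}\Big)^{d-1}\int_{\partial\Gamma}\int_{\mathbb R}\frac{|\Lambda_1\cap(\Lambda_2+tm)|}{t^2}\,dt\,d\sigma .$$

As a check, take two unit balls. Both chords have length $2|n\cdot m|$, and Theorem 1 gives
$$\operatorname{tr}(T_L-T_L^2)=\frac{L^{d-1}}{\pi^2(d-1)!}\Big[\log L+2\log2+1-\tfrac12\gamma_E-\tfrac32\psi\big(\tfrac{d+1}2\big)+o(1)\Big].$$
This agrees with [SLMS].

### 1.4. Method

We write a resolvent trace as the integral of a local density that is *monotone in the domain*, as prediction errors are in Szegő's theory. Near $\partial\Lambda$ this lets us squeeze the domain between half-spaces. Away from $\partial\Lambda$ we flatten $\partial\Gamma$ instead, and solve the resulting problem exactly by Carleman's method [C]. This makes precise the picture of a Fermi surface as a family of one-dimensional systems [Sw]. The two regimes overlap, and matching them gives the expansion. Points with $n\cdot m=0$ need no separate treatment.

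Besides textbook analysis, we use two published results.

**Spectral factorization** [WM]. If $c:\mathbb R\to\mathbb C^{N\times N}$ is measurable and $K^{-1}\le c\le K$, then $c=g^*g$, where $g$ and $g^{-1}$ are boundary values of bounded holomorphic functions on the lower half-plane.

**Schatten bound** ([S2]; for matrices, [BM, Lemmas 3.4 and 4.1]). For $a$ as above, $0<q\le1$ and $L\ge2$,
$$\|P_{L\Lambda}\,a(D)\,P_{(L\Lambda)^c}\|_{S_q}^q\le C_qL^{d-1}\log L.\tag{1.3}$$

We use neither (1.1) nor the one-dimensional Fisher–Hartwig theorem.

## 2. Geometry

Fix one exponent $\beta$ for both $\Lambda$ and $\Gamma$.

**Lemma 5.** *Let $\Omega$ be regular and $0<r\le1/2$.*

*(a) Let $x\in\partial_r\Omega$. Then $x+y\in\Omega$ if $y\cdot n<-|y|^2/(2r)$, and $x+y\notin\Omega$ if $y\cdot n>|y|^2/(2r)$.*

*(b) The map $(x,t)\mapsto x+tn(x)$ is injective on $\partial_r\Omega\times(-r^2,r^2)$ and has Jacobian $1+O(r)$. The image point has distance $|t|$ from $\partial\Omega$.*

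*(c) For $t\le r^2$, the part of $\{\operatorname{dist}(\cdot,\partial\Omega)<t\}$ outside the image has measure $O(tr^\beta)$.*

*Proof.* Part (a) restates the two ball conditions. These conditions also show that $x$ is the unique boundary point nearest to $x+tn$, which gives injectivity and the distance.

For $x,x'\in\partial_r\Omega$, the inner ball at either point is disjoint from the outer ball at the other. Hence $|x-x'\pm r(n+n')|\ge2r$. Adding the squares gives $|n-n'|\le|x-x'|/r$. So the map is Lipschitz, and its tangential differential is within $r$ of an isometry. This proves (b).

By the area formula and (1.2), the image of $\partial_r\Omega\times(-t,t)$ has measure $2t\sigma(\partial\Omega)+O(tr^\beta)$. The second condition in (1.2) now gives (c). ∎

Let $\delta(x)=\operatorname{dist}(x,\Omega^c)$. For measurable $F$ with $0\le F\le1$, a unit vector $e$ and $0<t\le1/8$,
$$\int_\Omega F(\delta(x))\big[1_{\Omega^c}(x+te)+1_{\Omega^c}(x-te)\big]dx=\int_{\partial\Omega}\int_0^{t|n\cdot e|}F(\tau)\,d\tau\,d\sigma+O(t^{1+\beta/2}).\tag{2.1}$$
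Indeed, the integrand vanishes where $\delta>t$. Apply Lemma 5 with $r=\sqrt{2t}$ and write $x=x_0-\tau n$. By (a), the bracket equals $1_{\{\tau<t|n\cdot e|\}}$ unless $\tau$ is within $O(t^{3/2})$ of $t|n\cdot e|$. Parts (b), (c) and (1.2) bound the remaining errors. Taking $F=1$ gives
$$|\Omega\triangle(\Omega+te)|=tV_\Omega(e)+O(t^{1+\beta/2}).\tag{2.2}$$

From now on $\delta(x)=\operatorname{dist}(x,\Lambda^c)$. For $0<\varepsilon\le2^{-16}$ put
$$\chi=1-e^{-\delta/\varepsilon},\qquad I_\varepsilon(e)=\int_\Lambda\chi(x)^2\int_{\mathbb R}\frac{1_{\Lambda^c}(x+te)}{t^2}\,dt\,dx .$$
The function $\chi$ vanishes outside $\Lambda$ and is $\varepsilon^{-1}$-Lipschitz.

**Lemma 6.** *Uniformly in $e$,*
$$I_\varepsilon(e)=\mathcal E_\Lambda(e)+\int_{\partial\Lambda}|n\cdot e|\Big(\log\frac{|n\cdot e|}{2\varepsilon}+\gamma_E\Big)d\sigma+O(\varepsilon^{\beta/4}).$$

*Proof.* Let $r=\sqrt\varepsilon$. Since $\int_\Lambda(1-\chi^2)=O(\varepsilon)$, formula (2.2) shows that the range $|t|>r$ contributes
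$$\mathcal E_\Lambda(e)+V_\Lambda(e)\big(1+\log(1/r)\big)+O(r^{\beta/2}).$$
Put $c=|n\cdot e|$. By (2.1), the range $|t|<r$ contributes
$$\int_{\partial\Lambda}\int_0^{rc}(1-e^{-\tau/\varepsilon})^2\Big(\frac c\tau-\frac1r\Big)d\tau\,d\sigma+O(r^{\beta/2}).$$
For all $X>0$ we have $\int_0^X(1-e^{-\tau})^2\,d\tau/\tau=\log(X/2)+\gamma_E+O(1/X)$. So the inner integral is $c[\log(rc/2\varepsilon)+\gamma_E-1]+O(r)$. Add the two contributions. ∎

## 3. A monotone local density

In Sections 3–6, fix a real number $u$ and put
$$K=e^{|u|},\qquad b_j=1+(e^u-1)a_j,\qquad b=b_11_\Gamma+b_21_{\Gamma^c},\qquad c=b^{-1}.$$
Then $K^{-1}\le b,c\le K$. We study
$$\mathcal D_L=\operatorname{tr}\big[W_{L\Lambda}(c)-W_{L\Lambda}(b)^{-1}\big].$$
**In these four sections, $\lesssim$ and $O(\cdot)$ allow constants $CK^C$, with $C$ independent of $u$.** All exponents are independent of $u$.

Operators act on matrix-valued functions column by column, with $\langle\varphi,\varphi'\rangle=\int\operatorname{tr}\varphi^*\varphi'$. Scalar functions are identified with multiples of the identity matrix. The Fourier transform $\hat\varphi$ is unitary, and $\|\cdot\|$ is the $L^2$ norm. Averaging $|e^{ip\cdot y}-1|^2$ over $|p|\le1/\ell$ gives
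$$\int_{|y|>\ell}|\varphi|^2\le C\sup_{|p|\le1/\ell}\|\hat\varphi(\cdot+p)-\hat\varphi\|^2.\tag{3.1}$$
The same holds with $\varphi$ and $\hat\varphi$ interchanged.

The symbol $c$ has total variation $\lesssim1$, so
$$\int|c(\xi+p)-c(\xi)|^j\,d\xi\lesssim|p|\qquad(j=2,4).\tag{3.2}$$
Let $c_\infty$ be the value of $c$ near infinity, and let $k\in L^2$ be the convolution kernel of $c(D)-c_\infty$. For measurable $E\subset\mathbb R^d$ define
$$\rho(E)=\langle P_Ek,W_E(c)^{-1}P_Ek\rangle=\max_{\varphi\in L^2(E)}\mathcal F(\varphi),\qquad \mathcal F(\varphi)=2\operatorname{Re}\langle\varphi,k\rangle-\langle\varphi,c(D)\varphi\rangle .$$
Thus $\rho$ is *increasing in $E$*. It is continuous under strong convergence of $P_E$, so the integrands below are measurable. By (3.1) and (3.2),
$$0\le\rho(E)\le K\|P_Ek\|^2\lesssim\frac1{1+\operatorname{dist}(0,E)}.\tag{3.3}$$

For any symbol $p$ with $K^{-1}\le p\le K$, the Schur complement formula reads
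$$W_\Omega(p^{-1})-W_\Omega(p)^{-1}=Y^*Y,\qquad Y=W_{\Omega^c}(p^{-1})^{-1/2}P_{\Omega^c}\,p^{-1}(D)P_\Omega.\tag{3.4}$$
Take $p=b$ and $\Omega=L\Lambda$. Then $P_{\Omega^c}c(D)P_\Omega$ has kernel $k(y-x)$, so the squared Hilbert–Schmidt norm of $Y$ is $\int_\Omega\rho(\Omega^c-x)\,dx$. Hence
$$L^{1-d}\mathcal D_L=L\int_\Lambda\rho_L(x)\,dx,\qquad\rho_L(x):=\rho\big(L(\Lambda^c-x)\big).\tag{3.5}$$
By (3.3), $L\rho_L\lesssim(\delta+1/L)^{-1}$. In particular, $L^{1-d}\mathcal D_L\lesssim\log L$.

## 4. The boundary layer

For a unit vector $n$ and $t>0$, put $H_t=\{y:y\cdot n>t\}$ and $\eta_n(t)=\rho(H_t)$. The function $\eta_n$ is decreasing, and $\eta_n(t)\lesssim(1+t)^{-1}$.

**Lemma 7 (locality).** *Let $\ell\ge t$ and $B=B(0,\ell)$. Then*
$$\rho(H_t\cup B^c)-\rho(H_t\cap B)\lesssim(t\ell)^{-1/2}.$$

*Proof.* Write $H=H_t$. Let $\varphi=W_H(c)^{-1}P_Hk$ be the maximizer and let $w=k-c(D)\varphi$. Then $w=0$ on $H$.

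*Step 1: an $L^4$ bound.* Choose $\zeta\in C_c^\infty(B(0,1))$ with $\zeta(0)=1$, and put $k_t=(1-\zeta(\cdot/t))k$. Then $P_Hk_t=P_Hk$. Moreover,
$$\hat k_t(\xi)=\int[\hat k(\xi)-\hat k(\xi-p/t)]\phi(p)\,dp$$
for a fixed Schwartz function $\phi$. By (3.2), $\|\hat k_t\|_{L^4}\lesssim t^{-1/4}$.

Take the Fourier transform in the directions $\xi'\in n^\perp$. For each $\xi'$ we obtain a Wiener–Hopf equation on $(t,\infty)$ with symbol $c(\xi'+\cdot\,n)=g^*g$. The operators $g^{\pm1}(D)$ preserve $L^2(t,\infty)$. With $P=P_{(t,\infty)}$, it follows that
$$W_{(t,\infty)}(g^*g)^{-1}P=g^{-1}(D)\,P\,(g^*)^{-1}(D).\tag{4.1}$$
On the Fourier side, $P$ is a Riesz projection conjugated by a unimodular function, so it is bounded on $L^4(\mathbb R)$. Also $g^{-1}$ has norm at most $K^{1/2}$. Raising the resulting estimate to the fourth power and integrating over $\xi'$, we get
$$\|\hat\varphi\|_{L^4}\lesssim\|\hat k_t\|_{L^4}\lesssim t^{-1/4}.$$

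*Step 2: decay.* Let $e_p(y)=e^{-ip\cdot y}$ with $|p|\le1/\ell$. Multiplying $w+c(D)\varphi=k$ by $e_p$ and subtracting gives
$$(e_p-1)w+c(D)(e_p-1)\varphi=(e_p-1)k-\big(c(D+p)-c(D)\big)e_p\varphi .$$
By (3.2), Hölder's inequality and Step 1, the right side has norm
$$\lesssim|p|^{1/2}+|p|^{1/4}t^{-1/4}\lesssim(t\ell)^{-1/4}.$$
Applying $W_H(c)^{-1}P_H$ gives this bound for $\|(e_p-1)\varphi\|$. The equation then gives it for $\|(e_p-1)w\|$. By (3.1),
$$\|P_{B^c}\varphi\|^2+\|P_{B^c}w\|^2\lesssim(t\ell)^{-1/2}.$$

*Step 3: comparison.* For every $\varphi'\in L^2$,
$$\mathcal F(\varphi+\varphi')=\rho(H)+2\operatorname{Re}\langle\varphi',w\rangle-\langle\varphi',c(D)\varphi'\rangle .$$
The choice $\varphi'=-P_{B^c}\varphi$ gives $\rho(H\cap B)\ge\rho(H)-K\|P_{B^c}\varphi\|^2$. If $\varphi'$ is supported in $H\cup B^c$, then $\langle\varphi',w\rangle=\langle\varphi',P_{B^c}w\rangle$. Hence $\rho(H\cup B^c)\le\rho(H)+K\|P_{B^c}w\|^2$. ∎

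Put $\kappa_0=\beta/(40+16d)$ and
$$\mathcal L(R)=\int_{\partial\Lambda}\int_0^\infty e^{-t/R}\eta_{n(x)}(t)\,dt\,d\sigma(x).$$

**Proposition 8.** *For $1/L\le\varepsilon\le2^{-16}$,*
$$L\int_\Lambda(1-\chi^2)\rho_L\,dx=2\mathcal L(\varepsilon L)-\mathcal L(\varepsilon L/2)+O(\varepsilon^{\kappa_0}\log L).$$

*Proof.* On $\Lambda$ we have $1-\chi^2=2e^{-\delta/\varepsilon}-e^{-2\delta/\varepsilon}$. The main term on the right equals
$$\int_{\partial\Lambda}\int_0^\infty(2e^{-t/\varepsilon}-e^{-2t/\varepsilon})\,L\eta_n(Lt)\,dt\,d\sigma .$$
Put $r=\varepsilon^{1/4}$. By (3.3), the ranges $\delta\ge r^2$ and $t\ge r^2$ contribute $O(\sqrt\varepsilon\log L)$.

On the rest, use the coordinates $x=x_0-tn$ of Lemma 5. We discard the points not covered, replace the Jacobian by $1$, and replace $\partial\Lambda$ by $\partial_r\Lambda$. By (3.3), each step costs $O(r^\beta\log L)$. For the first step, sum Lemma 5(c) over dyadic values of $t$. It remains to show, uniformly in $x_0\in\partial_r\Lambda$, that
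$$L\int_0^{r^2}|\rho_L(x_0-tn)-\eta_n(Lt)|\,dt\lesssim\varepsilon^{1/32}\log L.\tag{4.2}$$

Let $M=r^{-1/4}\ge2$ and $\lambda=2r^{1/2}\le1/2$. For $|y|<Mt$ and $t<r^2$ we have $|y-tn|^2/(2r)<\lambda t$. With $B=B(0,MLt)$, Lemma 5(a) therefore gives
$$H_{(1+\lambda)Lt}\cap B\ \subset\ L(\Lambda^c-x)\ \subset\ H_{(1-\lambda)Lt}\cup B^c .$$
By monotonicity, Lemma 7 and (3.3),
$$|\rho_L(x)-\eta_n(Lt)|\le\eta_n((1-\lambda)Lt)-\eta_n((1+\lambda)Lt)+O\Big(\min\Big\{1,\frac{M^{-1/2}}{Lt}\Big\}\Big).$$
Multiply by $L$ and integrate. After a change of variables, the difference of the two $\eta_n$ terms contributes at most
$$\Big(\frac1{1-\lambda}-\frac1{1+\lambda}\Big)\int_0^L\eta_n\lesssim\lambda\log L.$$
The last term contributes $O(M^{-1/2}\log L)$. This proves (4.2). ∎

## 5. The interior

For a positive symbol $p$, bounded above and below, put
$$Q(p)=\big\langle\chi,[W_\Lambda(p^{-1})-W_\Lambda(p)^{-1}]\chi\big\rangle .$$
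Since $P_{\Lambda^c}\chi=0$, formula (3.4) gives, for $K^{-1}\le p\le K$ and any constant matrix $c_0$,
$$0\le Q(p)\le K\|(p^{-1}-c_0)\hat\chi\|^2.\tag{5.1}$$
We also have $\int|v|^2|\hat\chi(v)|^2dv\le C\varepsilon^{-2}$.

For $\zeta\in\partial\Gamma$ with normal $m$, and $\tau\in\mathbb R$, define the flat symbol
$$p_{\zeta,\tau}(v)=\begin{cases}b_1(\zeta),&\tau+v\cdot m<0,\\ b_2(\zeta),&\tau+v\cdot m>0,\end{cases}$$
and the number
$$\mu(\zeta)=\int_0^1\frac{\operatorname{tr}\big[tb_1^{-1}+(1-t)b_2^{-1}-(tb_1+(1-t)b_2)^{-1}\big](\zeta)}{t(1-t)}\,dt .$$

**Lemma 9 (flat Fermi surface).** *We have $0\le\mu\lesssim1$ and*
$$\int_{\mathbb R}Q(p_{\zeta,\tau})\,d\tau=\frac{\mu(\zeta)}{2\pi}I_\varepsilon(m).$$
*The function $w=W_\Lambda(p_{\zeta,\tau})^{-1}\chi$ satisfies $\|\hat w\|_{L^2(|v|>M)}\lesssim\varepsilon^{-1}M^{-1/4}$ for $M\ge1$.*

*Proof. Reduction to scalars.* Write $b_1(\zeta)=Z^*Z$ and $b_2(\zeta)=Z^*\operatorname{diag}(e^{s_j})Z$. Here $Z^{\pm1}$ have norm at most $K^{1/2}$, and $e^{|s_j|}\le K^2$. This congruence diagonalizes $W_\Lambda(p_{\zeta,\tau})$. Both $Q$ and $\mu$ become sums of their scalar versions with the same weights $((Z^*)^{-1}Z^{-1})_{jj}$. So we may assume $N=1$, $b_1=1$ and $b_2=e^s$. Direct integration then gives $\mu=s(1-e^{-s})$.

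*The inverse.* Write $p=p_{\zeta,\tau}$ and $\Pi=1_{\{\tau+m\cdot D>0\}}$. Let $\mathcal H=-i\operatorname{sgn}(m\cdot D)$ be the Hilbert transform in direction $m$. Put
$$\theta=\tfrac s2\mathcal H1_\Lambda,\qquad g=\exp\big(\tfrac s21_\Lambda+i\theta\big),\qquad U=1_\Lambda e^{i\theta}.$$
On lines parallel to $m$, the functions $g^{\pm1}$ extend boundedly and holomorphically to the upper half-plane. So $g^{\pm1}$ preserve $\operatorname{Ran}\Pi$, and $\bar g^{\pm1}$ preserve $\operatorname{Ran}(1-\Pi)$.

Let $w_+=\Pi w$ and $w_-=w-w_+$. Then $|g|^2w_++w_-=\chi$ on all of $\mathbb R^d$. On $\Lambda$ this is the equation for $w$, and outside $\Lambda$ both sides vanish. Dividing by $\bar g$ and applying $\Pi$ gives $w_+=g^{-1}\Pi\bar g^{-1}\chi$. On $\Lambda$ we have $w=\chi+(1-e^s)w_+$. Therefore
$$w=\bar U\,p^{-1}(D)\,U\chi.\tag{5.2}$$

*Regularity.* The operator $\mathcal H$ is unitary and commutes with translations, so $\|U(\cdot+y)-U\|^2\lesssim|y|$. Since $|U|\le1$, also $\|U(\cdot+y)-U\|_{L^4}\lesssim|y|^{1/4}$. The projection $\Pi$ is bounded on $L^4$, uniformly in $\tau$ and $m$. Thus (5.2) and Hölder's inequality give
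$$\|w(\cdot+y)-w\|\lesssim\varepsilon^{-1}|y|^{1/4}\qquad(|y|\le1).$$
The bound on $\hat w$ follows from (3.1).

*The integral.* In $\Lambda$, differentiation of the Hilbert transform gives
$$\partial_m\theta(x)=\frac s{2\pi}\int_{\mathbb R}\frac{1_{\Lambda^c}(x+tm)}{t^2}dt .$$
This is $O(1/\delta)$, while $\chi\le\delta/\varepsilon$. So $U\chi$ is uniformly Lipschitz along lines parallel to $m$, and $\partial_m(U\chi)\in L^2$.

Let $j=|\hat\chi|^2-|\widehat{U\chi}|^2$. Then $\int j=0$ and $\int(v\cdot m)j(v)\,dv=-\int\chi^2\partial_m\theta$. By (5.2),
$$Q(p)=(e^{-s}-1)\int j(v)\big[1_{\{\tau+v\cdot m>0\}}-1_{\{\tau>0\}}\big]dv .$$
The bracket has $\tau$-integral $v\cdot m$. Hence $\int Q\,d\tau=(1-e^{-s})\int\chi^2\partial_m\theta=\frac\mu{2\pi}I_\varepsilon(m)$. ∎

**Proposition 10.** *For $L\ge L_0$, with $L_0$ independent of $u$ and $\varepsilon$,*
$$L\int_\Lambda\chi^2\rho_L\,dx=\frac1{(2\pi)^{d+1}}\int_{\partial\Gamma}\mu\, I_\varepsilon(m)\,d\sigma+O(\varepsilon^{-2}L^{-\kappa_0}).$$

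*Proof.* For a Hilbert–Schmidt operator $X$ defined on $L^2$ of a bounded set, Plancherel's theorem gives $\|X\|_{S_2}^2=(2\pi)^{-d}\int\|Xe^{i\xi\cdot x}\|^2d\xi$. Apply this to $X=Y\chi(\cdot/L)$, with $Y$ as in the derivation of (3.5). After rescaling,
$$L\int_\Lambda\chi^2\rho_L\,dx=\frac L{(2\pi)^d}\int_{\mathbb R^d}Q\big(b(\xi+\cdot/L)\big)\,d\xi.\tag{5.3}$$
Put $T=L^{\kappa_0}$ and $M=T^8$. The choice of $\kappa_0$ ensures
$$T(T/L)^{\beta/2}\le T^{-1},\qquad M^{1+d/2}L^{-1/4}\le T^{-2}.$$

*Far from $\partial\Gamma$.* We have
$$\int_{\operatorname{dist}(\xi,\partial\Gamma)\ge T/L}|c(\xi+v/L)-c(\xi)|^2d\xi\lesssim\frac{|v|^2}{LT}.$$
For $|v|\ge T$ this follows from (3.2). For $|v|<T$ no jump is crossed, and the integral is $\lesssim|v|^2/L^2$. By (5.1) with $c_0=c(\xi)$, this region contributes $O(\varepsilon^{-2}/T)$ to (5.3).

*Near $\partial\Gamma$.* Apply Lemma 5 to $\Gamma$ with $r=\sqrt{T/L}$. Since $Q\lesssim1$, the remaining part of (5.3) equals
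$$\frac1{(2\pi)^d}\int_{\partial_r\Gamma}\int_{-T}^TQ(\tilde p)\,d\tau\,d\sigma(\zeta)+O(Tr^\beta),\qquad\tilde p(v)=b\Big(\zeta+\frac{\tau m+v}L\Big).$$
Let $p=p_{\zeta,\tau}$. By Lemma 5(a), for $|v|\le M$ we have $|\tilde p-p|\lesssim M/L$ outside the slab $|\tau+v\cdot m|\le2M^2L^{-1/2}$. Hence
$$\|\tilde p-p\|_{L^2(|v|\le M)}\lesssim M^{1+d/2}L^{-1/4}.$$
The functions $\chi$ and $w$ are supported in $\Lambda$, so $|\hat\chi|+|\hat w|\lesssim1$. The resolvent identity and Lemma 9 now give
$$|Q(\tilde p)-Q(p)|\lesssim\|(\tilde p-p)\hat\chi\|+\|(\tilde p-p)\hat w\|\lesssim M^{1+d/2}L^{-1/4}+\varepsilon^{-1}M^{-1/4}\lesssim\varepsilon^{-1}T^{-2}.$$

So replacing $\tilde p$ by $p$ costs $O(\varepsilon^{-1}/T)$. Replacing $\partial_r\Gamma$ by $\partial\Gamma$ costs $O(Tr^\beta)$. Finally, (5.1) gives
$$Q(p_{\zeta,\tau})\lesssim\int_{|v|\ge|\tau|}|\hat\chi|^2\lesssim(\varepsilon\tau)^{-2},$$
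so extending the $\tau$-integral to $\mathbb R$ costs $O(\varepsilon^{-2}/T)$. Lemma 9 completes the proof. ∎

## 6. Matching

Define
$$\mathsf w_1=\frac1{(2\pi)^{d+1}}\int_{\partial\Gamma}\mu\,V_\Lambda(m)\,d\sigma,$$
$$\mathsf w_0=\frac1{(2\pi)^{d+1}}\int_{\partial\Gamma}\mu\Big[\mathcal E_\Lambda(m)+\int_{\partial\Lambda}|n\cdot m|\big(\log|n\cdot m|+\gamma_E\big)d\sigma\Big]d\sigma .$$

**Proposition 11.** *With $\kappa_1=\kappa_0^2/4$, for $L\ge2$,*
$$L^{1-d}\mathcal D_L=\mathsf w_1\log L+\mathsf w_2+O(L^{-\kappa_1}),\tag{6.1}$$
*where*
$$\mathsf w_2=\mathsf w_0+\lim_{R\to\infty}\big[\mathcal L(R)-\mathsf w_1\log R\big].\tag{6.2}$$

*Proof.* Put $\Phi(L)=L^{1-d}\mathcal D_L-\mathsf w_1\log L$ and $\mathcal L_0(R)=\mathcal L(R)-\mathsf w_1\log R$. Add Propositions 8 and 10 and insert Lemma 6. With $R=\varepsilon L$, the logarithms combine as $\log(2R)+\log\frac1{2\varepsilon}=\log L$. Hence
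$$\Phi(L)=2\mathcal L_0(R)-\mathcal L_0(R/2)+\mathsf w_0+O\big(\varepsilon^{\kappa_0}\log L+\varepsilon^{-2}L^{-\kappa_0}\big).\tag{6.3}$$
The main term depends only on $R$. Given a large $L$, take $R=L^{1-\kappa_0/3}$, and use this same $R$ for every $L'\in[L,2L]$. Then $|\Phi(L')-\Phi(L)|\lesssim L^{-\kappa_1}$. For bounded $L$ this is immediate from (3.3) and (3.5). Summing over dyadic scales shows that $\Phi$ has a limit $\mathsf w_2$ and that (6.1) holds.

By (6.3), the function $X(R)=\mathcal L_0(R)+\mathsf w_0-\mathsf w_2$ satisfies $X(R)=\frac12X(R/2)+o(1)$. It is locally bounded, so it tends to zero. This is (6.2). ∎

## 7. Proof of Theorem 3

For $|\operatorname{Im}u|<\pi$ put
$$f_u(t)=\frac{e^ut}{1-t+e^ut},\qquad\text{so that}\qquad f_u(\mathsf t(z))=\mathsf t(z-u).$$
Let $\Psi_L(f)=L^{1-d}\Delta_L(f)-\mathfrak W_1(f)\log L$. This functional vanishes on affine functions. Since $(1-e^{-u})f_u(t)=1-(1-t+e^ut)^{-1}$, for real $u$ we have
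$$(1-e^{-u})\Psi_L(f_u)=L^{1-d}\mathcal D_L-\mathsf w_1\log L.\tag{7.1}$$

**An a priori bound.** On each closed substrip of $|\operatorname{Im}u|<\pi$ we have $|1-t+e^ut|\ge C^{-1}(1-t+|e^u|t)$. For operators $0\le X,X'\le1$,
$$f_u(X)-f_u(X')=e^u(1-X+e^uX)^{-1}(X-X')(1-X'+e^uX')^{-1}.$$
Also $|f_u|\le C$. So the $j$-th singular value of the left side is at most $C\min\{1,e^{|\operatorname{Re}u|}s_j(X-X')\}$. For $0<q\le1$ this gives
$$\|f_u(X)-f_u(X')\|_{S_1}\le Ce^{q|\operatorname{Re}u|}\|X-X'\|_{S_q}^q .$$

Apply this with $X=a(D)$, $P=P_{L\Lambda}$ and $X'=PXP+P^\perp XP^\perp$. Then $\Delta_L(f)=\operatorname{tr}P[f(X')-f(X)]P$, and (1.3) bounds $X-X'$. Applied to matrices, the same inequality bounds the numerator in $\mathfrak W_1(f_u)$ by $Ce^{q|\operatorname{Re}u|}(t(1-t))^q$. Therefore $\Psi_L(f_u)$ is holomorphic in $u$, and on closed substrips
$$|\Psi_L(f_u)|\le C_qe^{q|\operatorname{Re}u|}\log L.\tag{7.2}$$

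**Interpolation.** Let $L\le L'\le2L$. For a large fixed integer $\nu$, consider
$$\frac{(1-e^{-u})\,(\Psi_{L'}-\Psi_L)(f_u)}{\cosh^\nu(u/4)}.$$
The constant in (6.1) is $Ce^{C|u|}$, so by (7.1) this function is $O(L^{-\kappa_1})$ uniformly on $\mathbb R$. By (7.2), it is $O(\log L)$ on $|\operatorname{Im}u|\le\pi-\vartheta/2$. The three-lines theorem makes it $O(L^{-\kappa_2})$ on $|\operatorname{Im}u|\le\pi-\vartheta$, for some $\kappa_2>0$. In particular, $\Psi_L(f_u)$ converges locally uniformly on $|\operatorname{Im}u|<\pi$ to a holomorphic function. Near $u=0$ this uses the maximum principle.

On the lines $u=x\pm i(\pi-\vartheta)$ we have $|1-e^{-u}|\ge1$. Using (7.2) with $q=\gamma/4$ and taking a weighted geometric mean, we find on these lines
$$|(\Psi_{L'}-\Psi_L)(f_u)|\le C\min\{e^{\nu|x|}L^{-\kappa_2},\,e^{\gamma|x|/4}\log L\}\le Ce^{\gamma|x|/2}L^{-\kappa}$$
for some $\kappa>0$.

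**General test functions.** Let $f\in\mathcal A_{\vartheta,\gamma}$. We may assume $f(0)=f(1)=0$. Apply the residue theorem to $w\mapsto F_f(w)/(1-e^{z-w})$ on the strip $|\operatorname{Im}w|\le\vartheta$. This gives, for $0<t<1$ and then by continuity on $[0,1]$,
$$f(t)=\frac1{2\pi i}\int_{\mathbb R}\Big[F_f(x-i\vartheta)f_{x+i(\pi-\vartheta)}(t)-F_f(x+i\vartheta)f_{x-i(\pi-\vartheta)}(t)\Big]dx.\tag{7.3}$$
The a priori bounds with $q<\gamma$ allow $\Delta_L$ and $\mathfrak W_1$ to pass under the integral. Hence
$$|\Psi_{L'}(f)-\Psi_L(f)|\le C\|f\|_{\vartheta,\gamma}L^{-\kappa}.$$
Dyadic summation proves Theorem 3, with $\mathfrak W_2=\lim\Psi_L$. By dominated convergence, $\mathfrak W_2$ also passes under the integral in (7.3). It is thus determined by the holomorphic function $u\mapsto\mathfrak W_2(f_u)$, which satisfies
$$(1-e^{-u})\,\mathfrak W_2(f_u)=\mathsf w_2\qquad(u\in\mathbb R).\tag{7.4}$$
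∎

## 8. The coefficient for the Fermi gas

Let $a=1_\Gamma$ from now on. For $f(0)=0$ we then have $\Delta_L(f)=\operatorname{tr}f(T_L)-f(1)|\Lambda||\Gamma|(L/2\pi)^d$. In the variable $z=\log\frac{1-t}t$, the coefficients in Theorem 1 are
$$\mathfrak W_1(f)=\frac{\mathsf A}{(2\pi)^{d+1}}\int_{\mathbb R}F_f\,dz,\qquad\mathfrak M(f):=\frac1{(2\pi)^{d+1}}\int_{\mathbb R}F_f(z)\Big[\mathsf B-\mathsf A\operatorname{Re}\psi\Big(\frac12+\frac{iz}{2\pi}\Big)\Big]dz .$$
We show that $\mathfrak W_2=\mathfrak M$, which proves Theorem 1 for $f\in\mathcal A$.

The bound $|f_u(t)-t|\le Ce^{q|\operatorname{Re}u|}(t(1-t))^q$ from Section 7 shows that $\mathfrak M(f_u)$ is holomorphic and that $\mathfrak M$ passes under the integral in (7.3). So it suffices to treat $f_u$ for a fixed real $u\ne0$. Put $s=-u$. Then $c=e^{s1_\Gamma}$ and $\mu=s(e^s-1)=u(1-e^{-u})$.

**Step 1: the half-space density.** Fix $n$. For $\xi'\in n^\perp$ let $J=\{\xi\in\mathbb R:\xi'+\xi n\in\Gamma\}$. By the area formula, almost every such line meets $\partial\Gamma$ transversally in finitely many points, and $\int\#\partial J\,d\xi'=V_\Gamma(n)$.

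In (4.1) we may take $g=\exp(\frac s2(1_J-i\mathcal H1_J))$, with $\mathcal H$ the Hilbert transform on $\mathbb R$. The functions $g^{\pm1}-1$ lie in the Hardy space $H^2$ of the lower half-plane. Write $g(\xi)-1=\int_0^\infty\check g(\tau)e^{-i\tau\xi}d\tau$. We have
$$\bar g^{-1}(|g|^2-1)=(g-1)+(1-\bar g^{-1}),$$
and the kernel of the last term is supported in $\tau\le0$. So (4.1) and Plancherel's theorem give
$$\eta_n(t)=(2\pi)^{1-d}\int_{n^\perp}\int_t^\infty|\check g(\tau)|^2d\tau\,d\xi' .$$

Let $y=1/(2R)$, let $\mathcal P_y(t)=y/(\pi(t^2+y^2))$ be the Poisson kernel, and put $\omega=\mathcal P_y*1_J$. Then
$$\begin{aligned}\int_0^\infty e^{-t/R}\int_t^\infty|\check g|^2d\tau\,dt&=\frac1{4\pi y}\int\big(|g(\xi)-1|^2-|g(\xi-iy)-1|^2\big)d\xi\\&=\frac1{4\pi y}\int\big(e^{s1_J}-e^{s\omega}\big)d\xi .\end{aligned}\tag{8.1}$$
For the last equality, note that $2\operatorname{Re}(g-1)=|g|^2-1-|g-1|^2$ is integrable, and that Poisson convolution preserves its integral.

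**Step 2: the limit $y\to0$.** With $E(x)=e^x-1-x$,
$$e^{s1_J}-e^{s\omega}=-se^{s1_J}(\omega-1_J)-e^{s1_J}E\big(s(\omega-1_J)\big).$$
We have $\int_{J^c}\omega=\int_J(1-\omega)=\int_0^\infty\mathcal P_y(t)|J\triangle(J+t)|\,dt$. So the first term, divided by $y$ and integrated in $\xi$ and $\xi'$, gives
$$\frac\mu\pi\int_0^\infty\frac{|\Gamma\triangle(\Gamma+tn)|}{t^2+y^2}dt=\frac\mu\pi\Big[\mathcal E_\Gamma(n)+V_\Gamma(n)\Big(1+\log\frac1y\Big)\Big]+o(1).$$
This holds uniformly in $n$, by (2.2).

The second term is bounded by $C\min\{1,y/\operatorname{dist}(\xi,\partial J)\}^2$. Its $\xi$-integral divided by $y$ is therefore at most $C\#\partial J$. This justifies dominated convergence in $\xi'$ and over $\partial\Lambda$. At distance $yx$ from an endpoint of $J$, the quantity $|\omega-1_J|$ tends to $v=\pi^{-1}\operatorname{arccot}x$. So each endpoint contributes, in the limit,
$$-\int_0^\infty\big[E(sv)+e^sE(-sv)\big]dx=-\frac\mu\pi\,\Xi(s),$$
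where an integration by parts gives
$$\Xi(s)=\pi\int_0^{1/2}\cot(\pi v)\Big[1-\frac{\sinh(s(\frac12-v))}{\sinh(s/2)}\Big]dv .$$

Here $\Xi(0)=2\pi\int_0^{1/2}v\cot(\pi v)\,dv=\log2$. For $0<v<1$ and $j\ge1$,
$$\frac{\sinh(s(\frac12-v))}{\sinh(s/2)}=\sum_{j\ge1}\frac{8\pi j\sin(2\pi jv)}{s^2+4\pi^2j^2},\qquad\int_0^{1/2}\cot(\pi v)\sin(2\pi jv)\,dv=\frac12 .$$
After subtracting the series for $s=0$, the coefficients are $O(j^{-3})$, so we may integrate termwise:
$$\Xi(s)=\log2+\sum_{j\ge1}\Big(\frac1j-\frac j{j^2+(s/2\pi)^2}\Big)=\log2+\gamma_E+\operatorname{Re}\psi\Big(1+\frac{iu}{2\pi}\Big).$$

Inserting these results in (8.1) gives
$$\lim_{R\to\infty}[\mathcal L(R)-\mathsf w_1\log R]=\frac\mu{(2\pi)^{d+1}}\Big[\int_{\partial\Lambda}\mathcal E_\Gamma(n)\,d\sigma+\mathsf A\Big(1-\gamma_E-\operatorname{Re}\psi\Big(1+\frac{iu}{2\pi}\Big)\Big)\Big].$$
By (6.2) and (7.4),
$$\mathfrak W_2(f_u)=\frac u{(2\pi)^{d+1}}\Big[\mathsf B+\mathsf A\Big(1-\operatorname{Re}\psi\Big(1+\frac{iu}{2\pi}\Big)\Big)\Big].\tag{8.2}$$

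**Step 3: comparison with $\mathfrak M$.** Put $\nu=u/2\pi$ and $F=F_{f_u}$, so that $F(z)=-\int_0^u\mathsf t'(z-v)\,dv$. The standard transform $-\int\mathsf t'(z)e^{iyz/2\pi}dz=\frac{y/2}{\sinh(y/2)}$ gives
$$\int F=u,\qquad\int F(z)\cos\frac{yz}{2\pi}\,dz=\frac{\pi\sin\nu y}{\sinh(y/2)} .$$
Gauss's formula $\psi(w)=\int_0^\infty\big(\frac{e^{-y}}y-\frac{e^{-wy}}{1-e^{-y}}\big)dy$ then yields
$$\begin{aligned}\int F(z)\operatorname{Re}\psi\Big(\frac12+\frac{iz}{2\pi}\Big)dz&=u\int_0^\infty\Big(\frac{e^{-y}}y-\frac{\sin\nu y}{4\nu\sinh^2(y/2)}\Big)dy\\&=u\Big[-1+\int_0^\infty\Big(\frac{e^{-y}}y-\frac{\cos\nu y}{e^y-1}\Big)dy\Big]=u\big[\operatorname{Re}\psi(1+i\nu)-1\big].\end{aligned}$$
The second line is an integration by parts, using $(4\sinh^2(y/2))^{-1}=-\frac d{dy}(e^y-1)^{-1}$. Thus $\mathfrak M(f_u)$ equals (8.2). ∎

## 9. The remaining proofs

**Proof of Theorem 2.** We use one-sided approximation, as in Freud's Tauberian remainder theorem (see [K]). We may assume $\gamma\le1$. Write $\lambda=\mathsf t(z_0)$, so that $e^{|z_0|}\asymp(\lambda(1-\lambda))^{-1}$. For $p\ge1$ let
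$$\phi_p(z)=e^{-z^2}\,\frac{pz-\sin pz}{(pz)^3}.$$
This function is even and entire. On $\mathbb R$ it is comparable to $e^{-z^2}(1+p|z|)^{-2}$. On $|\operatorname{Im}z|\le1$ it is bounded by $Ce^{p-(\operatorname{Re}z)^2}$.

Put $\Theta(z)=\int_z^\infty\phi_p^2\big/\int_{\mathbb R}\phi_p^2$. Since $\int\phi_p^2\asymp1/p$, we have $|\Theta(z)-1_{\{z<0\}}|\le C_0\phi_p(z)$ on $\mathbb R$, with $C_0$ independent of $p$. Define $f_\pm$ by
$$f_\pm(\mathsf t(z))=\Theta(z-z_0)\pm C_0\phi_p(z-z_0).$$
Then $f_\pm(0)=0$, $f_\pm(1)=1$ and $f_-\le1_{(\lambda,1]}\le f_+$. The bounds on $\phi_p$, together with $\int(1_{\{z<z_0\}}-\mathsf t(z))\,dz=z_0$, give
$$\|f_\pm\|_{1,\gamma}\le Ce^{3p+\gamma|z_0|},\qquad\int F_{f_\pm}=z_0+O(1/p),\qquad|\mathfrak M(f_\pm)|\le Ce^{\gamma|z_0|}.$$

Now $\operatorname{tr}f_-(T_L)\le N_L(\lambda)\le\operatorname{tr}f_+(T_L)$. By Theorem 3 and Section 8, the error in Theorem 2 is at most
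$$CL^{d-1}\Big(\frac{\log L}p+e^{\gamma|z_0|}+e^{3p+\gamma|z_0|}L^{-\kappa}\Big).$$
Choose $p=1+\frac\kappa3\log L$. ∎

**End of the proof of Theorem 1.** Put $\|f\|_*=\int_0^1|f'(\lambda)|(\lambda(1-\lambda))^{-\gamma}d\lambda$. Since $f=\int_0^1f'(\lambda)1_{(\lambda,1]}\,d\lambda$, we have $\operatorname{tr}f(T_L)=\int_0^1f'(\lambda)N_L(\lambda)\,d\lambda$. Theorem 2 gives $|\Psi_L(f)|\le C\|f\|_*$, uniformly in $L$. The same representation of $f$ gives $|\mathfrak M(f)|\le C\|f\|_*$.

Consider those $f$ for which $(f\circ\mathsf t)'$ is the convolution of a Gaussian with a continuous compactly supported function. They belong to $\mathcal A_{1,1}$, so $\Psi_L(f)\to\mathfrak M(f)$ for them. They are dense for $\|\cdot\|_*$, so the convergence extends to all $f$ with $\|f\|_*<\infty$. ∎

Since $\mathfrak M\ne0$, dominated convergence also shows that the remainder in Theorem 2 cannot be $o(L^{d-1})$ for every $\lambda$.

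**Proof of Corollary 4.** For (a), the function $\log(1-t+e^ut)=\int_0^uf_v(t)\,dv$ belongs to $\mathcal A$. For real $u$, integrate $\mathfrak W_1(f_v)=\mathsf Av/(2\pi)^{d+1}$ and (8.2), using
$$\frac d{d\nu}\log\big(G(1+i\nu)G(1-i\nu)\big)=2\nu\big(1-\operatorname{Re}\psi(1+i\nu)\big).$$
The coefficients extend to complex $u$ by analytic continuation, with the logarithms vanishing at $u=0$.

Part (b) is Theorem 1 together with the standard integral $\int_0^1\frac{h_\alpha(t)}{t(1-t)}dt=\frac{\pi^2(1+\alpha)}{6\alpha}$; see [LSS].

For (c), the set $\Lambda_1\cup\Lambda_2$ is regular, and every term in (b) is additive in $\Lambda$ except the one containing $\mathcal E_\Lambda$. Since $|\Omega\triangle(\Omega+te)|=2|\Omega|-2|\Omega\cap(\Omega+te)|$,
$$\mathcal E_{\Lambda_1}(e)+\mathcal E_{\Lambda_2}(e)-\mathcal E_{\Lambda_1\cup\Lambda_2}(e)=2\int_{\mathbb R}\frac{|\Lambda_1\cap(\Lambda_2+te)|}{t^2}\,dt .$$
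Inserting this in (b) gives (c). ∎

## References

[A] A. Azimifard, *Plunge bounds for Fourier concentration operators: geometry, smoothing, and wave packets*, arXiv:2610.09406.

[BM] L. Bollmann, P. Müller, *The Widom–Sobolev formula for discontinuous matrix-valued symbols*, arXiv preprint, November 2023.

[BW] E. Basor, H. Widom, *Toeplitz and Wiener–Hopf determinants with piecewise continuous symbols*, J. Funct. Anal. 50 (1983), 387–413.

[C] T. Carleman, *Sur la résolution de certaines équations intégrales*, Ark. Mat. Astr. Fys. 16 (1922).

[GK] D. Gioev, I. Klich, *Entanglement entropy of fermions in any dimension and the Widom conjecture*, Phys. Rev. Lett. 96 (2006), 100503.

[JK] B.-Q. Jin, V. E. Korepin, *Quantum spin chain, Toeplitz determinants and the Fisher–Hartwig conjecture*, J. Stat. Phys. 116 (2004), 79–95.

[K] J. Korevaar, *Tauberian Theory*, Springer, 2004.

[KL] A. Kulikov, M. Dam Larsen, *Sharp estimates for eigenvalues of localization operators with applications to area laws*, arXiv:2603.23832.

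[LSS] H. Leschke, A. V. Sobolev, W. Spitzer, *Scaling of Rényi entanglement entropies of the free Fermi-gas ground state: a rigorous proof*, Phys. Rev. Lett. 112 (2014), 160403.

[LW] H. J. Landau, H. Widom, *Eigenvalue distribution of time and frequency limiting*, J. Math. Anal. Appl. 77 (1980), 469–481.

[MZ] P. Ma, D. Zheng, *Widom asymptotics for spatial compressions of Schrödinger spectral projections*, arXiv:2610.29076.

[S1] A. V. Sobolev, *Pseudo-differential operators with discontinuous symbols: Widom's conjecture*, Mem. Amer. Math. Soc. 222 (2013), no. 1043.

[S2] A. V. Sobolev, *On the Schatten–von Neumann properties of some pseudo-differential operators*, J. Funct. Anal. 266 (2014), 5886–5911.

[S3] A. V. Sobolev, *Wiener–Hopf operators in higher dimensions: the Widom conjecture for piece-wise smooth domains*, Integral Equations Operator Theory 81 (2015), 435–449.

[S4] A. V. Sobolev, *Functions of self-adjoint operators in ideals of compact operators*, J. London Math. Soc. 95 (2017), 157–176.

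[SLMS] N. R. Smith, P. Le Doussal, S. N. Majumdar, G. Schehr, *Counting statistics for noninteracting fermions in a d-dimensional potential*, arXiv:2008.01045.

[SW] C. Schütt, E. Werner, *The convex floating body*, Math. Scand. 66 (1990), 275–290.

[Sw] B. Swingle, *Rényi entropy, mutual information, and fluctuation properties of Fermi liquids*, arXiv:1007.4825.

[W] H. Widom, *On a class of integral operators with discontinuous symbol*, in Toeplitz Centennial (Tel Aviv, 1981), Birkhäuser, 1982, 477–500.

[WM] N. Wiener, P. Masani, *The prediction theory of multivariate stochastic processes, I*, Acta Math. 98 (1957), 111–150.
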